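\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\claim}[1]{\medskip\noindent\underline{\textbf{Claim #1:}}\ }
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}

\begin{document}

\begin{center}
\textbf{$\ZZ_p$-EXTENSIONS WITH PRESCRIBED IWASAWA INVARIANTS}
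\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract}
In a $\ZZ_p$-extension of a number field, the exponent of $p$ in the class number of the $n$th layer is $\mu p^n+\lambda n+\nu$ for large $n$ (Iwasawa's Theorem). This paper is about the values that the three invariants can take. For every prime $p$, every pair $(\lambda,\mu)$ of nonnegative integers is shown to occur. When $p$ is odd and $\lambda\ge1$, the invariant $\nu$ may in addition be any integer. The towers are built so that their Iwasawa modules, like the Picard modules of towers of graphs, are quotients of a module of divisors supported on finitely many Galois orbits.

\section{Introduction}

Let $p$ be a prime, and let $K_\infty/K$ be a $\ZZ_p$-extension of a number field, with layers $K_n$. Iwasawa \cite{Iwa59} proved that the exponent of $p$ in the class number of $K_n$ equals $\mu p^n+\lambda n+\nu$ for all large $n$, where $\lambda,\mu\ge0$ and $\nu$ are integers. The inverse problem asks whether, for a given $p$, every pair $(\lambda,\mu)$ arises in this way.

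Iwasawa \cite{Iwa73} found towers with arbitrarily large $\mu$. Ozaki \cite{Oz} took up the inverse problem. He showed that every value of $\mu$ occurs for odd $p$, and that every finite module over the Iwasawa algebra $\Lambda\cong\ZZ_p[[T]]$ is an Iwasawa module. Fujii, Ohgi and Ozaki \cite{FOO} obtained every value of $\lambda$ for $p=2,3,5$. To our knowledge the problem has remained open for pairs, and for general $p$ even for $\lambda$ alone. Its counterpart for coverings of graphs was recently treated by Kataoka \cite{Kat}.

\medskip
\noindent Our Main Theorem solves the problem for all primes.

\begin{Theorem}\label{main}
Let $p$ be a prime and let $\lambda,\mu\ge0$ be integers. There are infinitely many number fields $L$ having a $\ZZ_p$-extension with Iwasawa invariants $\lambda$ and $\mu$. Its Iwasawa module can be taken pseudo-isomorphic to
$$(\Lambda/T)^{\lambda}\oplus(\Lambda/p)^{\mu}.$$
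\end{Theorem}

\noindent The same construction controls the constant term.

\begin{Theorem}\label{nu}
Let $\lambda\ge1$, $\mu\ge0$ and $\nu$ be integers, and assume that $p$ is odd or that $\mu=0$. Then some $\ZZ_p$-extension of a number field has invariants $(\lambda,\mu,\nu)$. For odd $p$ this is also true when $\lambda=0$ and $\nu\ge5$.
\end{Theorem}

The towers we construct are not cyclotomic. We do not determine the possible $\nu$ when $p=2$ and $\mu>0$, nor which $\nu\le4$ occur when $\lambda=0$ and $\mu>0$.

Our construction has a parallel in Gonet's work on graphs \cite{Gon}. There the fibers above the finitely many vertices of a base graph span a free $\Lambda$-module $\Div_\Lambda$, and one quotient of this module yields the Jacobians of all the layers. A number field has infinitely many primes, and in general no finite set of fibers is known to generate its Iwasawa module. We choose the field so that a specified finite set does, and so that an automorphism of order $p$ fixes all the generators. Chevalley's formula for the fixed classes then gives the whole class number, where it would ordinarily give a lower bound.

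Several ingredients have earlier sources. Producing $\mu$ by ramifying primes that split completely in an anticyclotomic tower is Iwasawa's idea \cite{Iwa73}; see also \cite{HW}. Controlling class groups along a chain of cyclic extensions of degree $p$ is Ozaki's method \cite{Oz}. The relation between primes above $p$ and the factor $T$ goes back to Greenberg \cite{Gre}. Lemma \ref{aux} is a form of the Gras--Munnier theorem, and Lemma \ref{seed} uses a standard argument about $p$-rational fields; see \cite{Gras} for both. Adjusting local conditions one prime at a time is in the style of Mazur and Rubin \cite{MR}.

Section \ref{prelim} collects the class field theory that we need. In Section \ref{towers} we introduce the divisor module, build a tower with the required $\lambda$ and with $\mu=0$, and then raise $\mu$ to the required value without changing $\lambda$.

\section{Preliminaries}\label{prelim}

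Section \ref{s21} recalls the formulas of Iwasawa and Chevalley. Section \ref{s22} contains two lemmas on cyclic extensions of degree $p$, and Section \ref{s23} describes the anticyclotomic characters of a CM field. For a multiplicative group $B$ we write $B/p$ for $B/B^p$.

\subsection{Class Groups and Iwasawa Modules}\label{s21}

For a number field $K$, let $E_K$ be its unit group and $A(K)$ the Sylow $p$-subgroup of its class group, and put $|A(K)|=p^{e(K)}$. Let $K_\infty/K$ be a $\ZZ_p$-extension with group $\Gamma$ and topological generator $\gamma$. Put $\Lambda=\ZZ_p[[\Gamma]]$ and $T=\gamma-1$. The \emph{Iwasawa module} $X(K_\infty)=\varprojlim A(K_n)$ is the Galois group of the maximal unramified abelian pro-$p$ extension of $K_\infty$. The next two theorems are in \cite[Chapter 13]{Was} and \cite[Chapter 13, \S4]{Lang}.

\begin{Theorem}[Iwasawa]\label{iwasawa}
The module $X=X(K_\infty)$ is finitely generated and torsion over $\Lambda$. For large $n$ it maps onto $A(K_n)$, and $e(K_n)=\mu p^n+\lambda n+\nu$. Here $\lambda=\dim_{\QQ_p}X\otimes\QQ_p$, and $\mu$ is the length of the localization of $X$ at $p\Lambda$.
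\end{Theorem}

\begin{Theorem}[Chevalley]\label{chevalley}
Let $K'/K$ be cyclic of degree $p$ with group $\Delta$, ramified at exactly $t$ places. Then
$$|A(K')^\Delta|=|A(K)|\,\frac{p^{t-1}}{[E_K:E_K\cap N K'^\times]}.$$
\end{Theorem}

\noindent By the Hasse norm theorem, a unit is a norm from $K'$ exactly when it is a local norm at every ramified place. At a ramified prime not above $p$, a unit is a local norm exactly when it is a local $p$th power.

\subsection{Cyclic Extensions with Prescribed Local Behavior}\label{s22}

For a number field or local field $K$, let $H(K)$ be the group of continuous homomorphisms from its absolute Galois group to $\FF_p$. By class field theory we view $\phi\in H(K)$ as a character of the id\`ele class group, or of $K^\times$ in the local case. The local components of a global $\phi$ satisfy
\begin{equation}\label{recip}
\sum_v\phi_v(x)=0\qquad(x\in K^\times).
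\end{equation}
The phrase ``unramified outside $\Sigma$'' includes the infinite places not in $\Sigma$. If $v\nmid p$ is a prime, the unramified line has codimension at most one in $H(K_v)$. If also $Nv\equiv1\pmod p$, then $H(K_v)$ is a plane, and its other $p$ lines are ramified.

For a finite set $\Sigma$ of places, let $V_\Sigma(K)\subset K^\times/p$ be the finite group of classes whose valuation is divisible by $p$ at every prime outside $\Sigma$. For any finite subgroup $V\subset K^\times/p$, Kummer theory identifies $\Gal(K(\mu_p,V^{1/p})/K(\mu_p))$ with $\Hom(V,\mu_p)$. The group $\Gal(K(\mu_p)/K)$ acts on this by scalars, so
\begin{equation}\label{disjoint}
\text{if $\mu_p\not\subset K$, no nonzero element of $H(K)$ factors through $K(\mu_p,V^{1/p})/K$.}
\end{equation}

\begin{Lemma}\label{aux}
Let $\Sigma$ be a finite set of places of $K$ containing those above $p$ and $\infty$, and let $\psi_v\in H(K_v)$ be given for $v\in\Sigma$. Put $V=V_\Sigma(K)$, $M=K(\mu_p,V^{1/p})$ and $f(x)=\sum_{v\in\Sigma}\psi_v(x)$. Fix a primitive $p$th root of unity $\zeta$, and define $g\in\Gal(M/K(\mu_p))$ by $g(x^{1/p})=\zeta^{f(x)}x^{1/p}$ for $x\in V$.

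If the Frobenius class of a prime $\fr\notin\Sigma$ in $M/K$ contains $g$, then there is a $\psi\in H(K)$ that has the given components on $\Sigma$, is ramified at $\fr$, and is unramified outside $\Sigma\cup\{\fr\}$.
\end{Lemma}

\begin{proof}
We have $N\fr\equiv1\pmod p$. The power residue symbol at a prime of $M$ with Frobenius $g$ gives a surjection $\rho:O_\fr^\times\to\FF_p$. It satisfies $\rho(x)=f(x)$ whenever $x$ is a unit at $\fr$ whose class lies in $V$.

Let $J$ be the id\`ele group. Consider the character $\sum_{v\in\Sigma}\psi_v-\rho$ of the open subgroup $J_\Sigma=\prod_{v\in\Sigma}K_v^\times\prod_{v\notin\Sigma}O_v^\times$. Suppose that $xy^p\in J_\Sigma$, with $x\in K^\times$ and $y\in J$. Then the class of $x$ lies in $V$, and after changing $x$ by a $p$th power we may assume that it is a unit at $\fr$. The character takes the value $f(x)-\rho(x)=0$ on $xy^p$. It therefore extends to the $\FF_p$-vector space $J/K^\times J^p$, and any extension is a suitable $\psi$.
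\end{proof}

\noindent The next lemma is a variant of \cite{Iwa56}.

\begin{Lemma}\label{oneprime}
Let $P$ be a finite set of primes of $K$, and let $K'/K$ be cyclic of degree $p$ and ramified at exactly one place $\fr$ outside $P$. If no nonzero element of $H(K)$ is unramified outside $P$, then no nonzero element of $H(K')$ is unramified outside the primes above $P$.
\end{Lemma}

\begin{proof}
Let $M$ be the maximal elementary abelian $p$-extension of $K'$ unramified outside $P$. Then $\Gal(M/K)$ is a $p$-group, and an inertia group above $\fr$ has order $p$. If this inertia group were a proper subgroup, it would lie in a normal subgroup of index $p$. The fixed field of that subgroup would be unramified outside $P$, which is impossible. So $M=K'$.
\end{proof}

\subsection{Anticyclotomic Characters}\label{s23}

Let $k$ be a CM field with maximal real subfield $F$, and denote complex conjugation by a bar. Let $v_0,\dots,v_\lambda$ be distinct primes of $F$ above $p$ that split in $k$, say $v_i=w_i\bar w_i$. Put $S=\{w_i,\bar w_i:0\le i\le\lambda\}$. We identify both $k_{w_i}$ and $k_{\bar w_i}$ with $F_{v_i}$, and write $U_i$ for the unit group of this local field.

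\begin{definition}\label{anti}
Let $u=(u_0,\dots,u_\lambda)$ be a family of continuous homomorphisms $u_i:U_i\to\ZZ_p$. For an ideal $\fa$ of $k$ prime to $S$, choose $h\ge1$ with $\fa^h=(\alpha)$ and put
$$\chi_u(\fa)=\frac1h\sum_{i=0}^{\lambda}u_i(\alpha/\bar\alpha)\in\QQ_p,$$
where $\alpha/\bar\alpha$ is taken in $k_{w_i}$ in the $i$th term. We write $\chi_{u_i}$ when the other members of the family are zero.
\end{definition}

\noindent This is well defined, because $\varepsilon/\bar\varepsilon$ is a root of unity for every $\varepsilon\in E_k$. Modulo any power of $p$ it is a ray class character. So it defines a continuous $\QQ_p$-valued Galois character unramified outside $S$. The following properties are immediate from the definition and reciprocity.
\begin{enumerate}
\item[(A1)] $\chi_u$ has values in $|A(k)|^{-1}\ZZ_p$, and values in $\ZZ_p$ on principal ideals.
\item[(A2)] Its components at $w_i$ and $\bar w_i$ restrict on $U_i$ to $-u_i$ and $u_i$, respectively.
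\item[(A3)] It vanishes on every prime of $k$ that is inert over $F$.
\end{enumerate}

\section{Towers of Number Fields and Their Divisor Modules}\label{towers}

In Section \ref{s31} we define the divisor module of a tower and give a criterion for it to map onto the Iwasawa module. The criterion involves only characters of order $p$ of the base field. In Section \ref{s32} we construct a CM field suited to this criterion, and in Section \ref{s33} we compute the class numbers in certain of its $\ZZ_p$-extensions. Theorems \ref{main} and \ref{nu} are proved in Section \ref{s34}.

\subsection{The Divisor Module}\label{s31}

Let $k$ be totally imaginary, and let $k_\infty/k$ be the $\ZZ_p$-extension cut out by a character $\chi$ onto $\ZZ_p$. Let $\theta\in H(k)$ be the reduction of $\chi$, and let $S$ be the set of primes ramified in $k_\infty$.

\begin{definition}\label{selmer}
Let $Q$ and $R$ be disjoint finite sets of primes outside $S$, and let $\psi_v\in H(k_v)$ be given for $v\in S\cup Q$. We denote by $\Sel(Q,R)$ the group of $\phi\in H(k)$ that are unramified outside $S\cup Q\cup R$ and satisfy $\phi_v\in\langle\theta_v,\psi_v\rangle$ for all $v\in S\cup Q$.
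\end{definition}

Now let $\psi\in H(k)$ be either zero or independent of $\theta$, and let $L$ be the field it cuts out. Put $\Delta=\Gal(L/k)$, $L_n=Lk_n$ and $L_\infty=Lk_\infty$, so that $G=\Gal(L_\infty/k)=\Gamma\times\Delta$. Write the set of primes outside $S$ that ramify in $L$ as a disjoint union $Q\cup R$. We assume:
\begin{enumerate}
\item[(D)] every prime of $S$ has decomposition group $G$, and every prime of $Q$ splits completely in $k_\infty$.
\end{enumerate}

\begin{definition}
Let $\Div_n$ be the free $\ZZ_p$-module on the primes of $L_n$ above $S\cup Q$. The \emph{divisor module} is $\Div_\Lambda=\varprojlim\Div_n$, the limit being taken under the norm maps.
\end{definition}

\noindent By (D) we have $\Div_\Lambda\cong\Lambda^Q\oplus\ZZ_p^S$, with $\Gamma$ acting trivially on the second summand. The group $\Delta$ fixes every prime above $S\cup Q$, so it acts trivially on all of $\Div_\Lambda$.

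\begin{proposition}\label{generate}
Assume (D), and form $\Sel(Q,R)$ with the local components of $\psi$. If $\Sel(Q,R)=\langle\theta,\psi\rangle$, then the class map $\Div_\Lambda\to X(L_\infty)$ is surjective. In particular $\Delta$ acts trivially on $X(L_\infty)$, and so does $\Gamma$ if $Q$ is empty.
\end{proposition}

\begin{proof}
The cokernel is $\Gal(M/L_\infty)$, where $M$ is the maximal unramified abelian pro-$p$ extension of $L_\infty$ in which the primes above $S\cup Q$ split completely. The extension $M/k$ is Galois and unramified outside $S\cup Q\cup R$, and its group $\cG$ is pro-$p$.

For $v\in S\cup Q$, a decomposition group $D_v\subset\cG$ maps injectively to $G$. Its image is $G$ for $v\in S$ and $\Delta$ for $v\in Q$. In either case $\Hom(D_v,\FF_p)=\langle\theta_v,\psi_v\rangle$. Hence
$$\Hom(\cG,\FF_p)\subset\Sel(Q,R)=\langle\theta,\psi\rangle=\Hom(G,\FF_p),$$
so $\cG$ and $G$ have the same Frattini quotient. Take $w\in S$. Then $D_w$ maps onto this quotient, so $D_w=\cG$. As $D_w$ injects into $G$, we get $M=L_\infty$.
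\end{proof}

\subsection{Constructing the Base Field}\label{s32}

Let $K_0=\QQ(\sqrt{1-4p})$, which is $\QQ(\sqrt{-7})$ when $p=2$. The prime $p$ splits in $K_0$. A reduced form of the discriminant of $K_0$ has first coefficient $a\le a_0=\lfloor\sqrt{(4p-1)/3}\rfloor$, and for each $a$ there are at most $a$ such forms. So the class number of $K_0$ is at most $a_0(a_0+1)/2$, which is less than $p$. Thus $A(K_0)=0$.

\subsubsection{Totally Real Fields with Many Primes above $p$}

\begin{definition}
Let $F$ be a totally real field that is unramified at $p$, and also at $7$ if $p=2$. Let $P$ be a nonempty set of primes of $F$ above $p$. The pair $(F,P)$ is \emph{admissible} if $A(FK_0)=0$ and no nonzero element of $H(F)$ is unramified outside $P$.
\end{definition}

\noindent By class field theory, the last condition says that $A(F)=0$ and that $E_F$ maps onto $\prod_{v\in P}O_v^\times/p$.

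\begin{Lemma}\label{seed}
An admissible pair exists.
\end{Lemma}

\begin{proof}
For $p=2$, take $F=\QQ(\sqrt{17})$ and let $P$ consist of one of the two primes above $2$. The class number of $F$ is $1$. In $\ZZ_2$ we have $4+\sqrt{17}\equiv\pm3\pmod 8$, so this unit and $-1$ generate $\ZZ_2^\times/2$. Since $17$ is inert in $K_0$, Lemma \ref{oneprime} gives $A(FK_0)=0$.

Let $p$ be odd. The fields $\QQ(\mu_{p^2})$ and $\QQ(\mu_p,p^{1/p})$ are distinct extensions of degree $p$ of $\QQ(\mu_p)$, and their compositum does not contain $K_0$. By Chebotarev's theorem there is a prime $\ell$, inert in $K_0$, such that $\ell\equiv1\pmod p$, $\ell\not\equiv1\pmod{p^2}$, and $p$ is a $p$th power modulo $\ell$. Let $F\subset\QQ(\mu_\ell)$ be the subfield of degree $p$. Then $p$ splits in $F$, and $A(FK_0)=0$ by Lemma \ref{oneprime}.

Let $M$ be the maximal elementary abelian $p$-extension of $F$ unramified outside $p$, and let $\QQ_1\subset\QQ(\mu_{p^2})$ be the subfield of degree $p$. By the Kronecker--Weber theorem, the Frattini quotient of the $p$-group $\Gal(M/\QQ)$ is $\Gal(F\QQ_1/\QQ)$. The prime $\ell$ is ramified in $F$ and inert in $\QQ_1$, so its decomposition group is all of $\Gal(M/\QQ)$. Its inertia group is then normal of order $p$, hence central, and has cyclic quotient. So $M/\QQ$ is abelian, and Kronecker--Weber gives $M=F\QQ_1$. This extension of $F$ is ramified at every prime above $p$. We may therefore let $P$ consist of any one of these primes.
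\end{proof}

\begin{Lemma}\label{step}
Let $(F,P)$ be admissible and put $k=FK_0$. Let $\Sigma_0$ be a finite set of primes of $F$ that split in $k$, containing all primes above $p$, and let $\psi_v\in H(F_v)$ be given for $v\in\Sigma_0$. Then there is a totally real cyclic extension $F'/F$ of degree $p$ with the following properties.
\begin{enumerate}
\item It is cut out by a character having the given components on $\Sigma_0$.
\item Exactly one prime $\fr$ outside $\Sigma_0$ ramifies in $F'$, and $\fr$ is inert in $k$.
\item If all the $\psi_v$ are unramified, then $F'$ and the set of primes above $P$ form an admissible pair.
\end{enumerate}
\end{Lemma}

\begin{proof}
We apply Lemma \ref{aux} to $F$, with trivial characters at the infinite places. If $p$ is odd, any quadratic subextension of $M/F$ lies in $F(\mu_p)$ and so is ramified above $p$. Hence $k\cap M=F$, and $\fr$ can be chosen inert in $k$.

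If $p=2$, we add to $\Sigma$ the primes above $7$. We prescribe the nontrivial unramified character at one of them and the trivial character at the others. Since $-7$ is a square at every prime of $\Sigma_0$, we have $f(-7)=1$. So $g$ moves $\sqrt{-7}$, and $\fr$ is inert in $k$.

Part (3) follows from Lemma \ref{oneprime}, applied to $F'/F$ with the set $P$ and to $F'K_0/k$ with the empty set.
\end{proof}

\noindent Taking all $\psi_v=0$ in Lemma \ref{step} multiplies $|P|$ by $p$. Taking them unramified and nonzero multiplies the local degrees by $p$. So there are admissible pairs in which $|P|$ and all the degrees $[F_v:\QQ_p]$, $v\in P$, are as large as we please.

\subsubsection{A CM Field with Cyclic $p$-Class Group}

\begin{proposition}\label{base}
Let $\lambda\ge0$ and $f_0\ge2$. There is a CM field $k$, unramified at $p$, with primes $v_0,\dots,v_\lambda$ as in Section \ref{s23}, such that:
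\begin{enumerate}
\item $[F_{v_i}:\QQ_p]\ge f_0$ for all $i$, and $E_F$ maps onto $\prod_{i=0}^\lambda U_i/p$;
\item $A(k)$ has order $p$, and every prime of $S$ has nontrivial class in it;
\item there is a surjective $u_0:U_0\to\ZZ_p$ for which $p\chi_{u_0}$ has image $\ZZ_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with an admissible pair $(F,P)$ and distinct primes $v_0,\dots,v_\lambda\in P$ of local degree at least $\max(f_0,\lambda+3)$. Put $k=FK_0$, and let $h$ be its class number, which is prime to $p$. The required field will be an extension $k'$ of degree $p$ of $k$.

\emph{Choice of a prime $\fl$.} Write $w_i^h=(\pi_i)$ and $y_i=\pi_i/\bar\pi_i$. Choose $\varepsilon_0\in E_F$ that is not a $p$th power in $U_0$. Looking at valuations, we see that $\varepsilon_0,y_0,\dots,y_\lambda$ are independent in $k^\times/p$. Let $M$ be obtained from $k(\mu_p)$ by adjoining their $p$th roots.

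The characters in $H(k)$ that factor through $M$ form a space of dimension at most $\lambda+2$. By (A1) and (A2), the reductions modulo $p$ of the characters $\chi_{u_0}$, for $u_0\in\Hom(U_0,\ZZ_p)$, form a space of dimension $[F_{v_0}:\QQ_p]>\lambda+2$. Fix a $u_0$ for which this reduction does not factor through $M$; it is necessarily surjective. By Chebotarev's theorem there is a prime $\fl\ne\bar\fl$ of $k$, with $N\fl\equiv1\pmod p$, such that
\begin{equation}\label{ell}
\chi_{u_0}(\fl)\in\ZZ_p^\times\quad\text{and none of $\varepsilon_0,y_0,\dots,y_\lambda$ is a $p$th power modulo $\fl$.}
\end{equation}

\emph{A character of conductor $\fl\bar\fl$.} For $\varepsilon\in E_k$, the root of unity $\varepsilon/\bar\varepsilon$ has order prime to $p$. For odd $p$ this holds because $k$ is unramified at $p$. For $p=2$ we have $\mu_4\not\subset k$, so otherwise some unit would lie in $\sqrt{-7}\,F$. That is impossible, since the nonzero elements of $\sqrt{-7}\,F$ have odd valuation at the primes of $k$ above $7$.

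Fix a surjection $\rho:(O_k/\fl)^\times\to\FF_p$. For $\fa$ prime to $\fl\bar\fl$, with $\fa^h=(\alpha)$, we may now define $\eta(\fa)=h^{-1}\rho(\alpha/\bar\alpha)$. This gives a character $\eta\in H(k)$ ramified exactly at $\fl$ and $\bar\fl$. By \eqref{ell} we have $\eta(w_i)\ne0$ for all $i$.

\emph{The field $k'$.} Let $l$ be the prime of $F$ below $\fl$, so that $F_l=k_\fl$. Let $\psi_l$ be the sum of $\eta_\fl$ and a nonzero unramified character, and let $\psi_v=0$ for $v\mid p$. Lemma \ref{step} gives a field $F'$, and we put $k'=F'K_0$. The extension $k'/k$ is split above $p$ and ramified at exactly three primes, namely $\fl$, $\bar\fl$ and the prime above $\fr$. Let $\Delta$ be its group, and let $\fL$ be the prime of $k'$ above $\fl$.

The restriction $\eta'$ of $\eta$ to $k'$ is unramified, because tame inertia has only one quotient of order $p$. At $\fL$ it agrees with the restriction of the nonzero unramified character $\eta_\fl-\psi_l$. As $k'_\fL/k_\fl$ is totally ramified, $\eta'(\fL)\ne0$.

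The unit $\varepsilon_0$ is not a local norm at $\fl$, so Theorem \ref{chevalley} gives
$$|A(k')_\Delta|=|A(k')^\Delta|\le p.$$
The character $\eta'$ factors through $A(k')_\Delta$, so this group has order $p$ and is generated by the class of $\fL$. By Nakayama's lemma that class generates $A(k')$ over $\ZZ_p[\Delta]$. It is fixed by $\Delta$, so $A(k')=A(k')^\Delta$ has order $p$.

\emph{Verification.} For each $i$ choose a prime $w_i'$ of $k'$ above $w_i$, and let $v_i'$ be the prime of $F'$ below it. The completions are unchanged, so (1) holds already with the units of $F$. We have $\eta'(w_i')=\eta(w_i)\ne0$, and applying complex conjugation gives the rest of (2).

Finally, write $\fl^h=(\alpha)$, so that $\fL^{ph}=(\alpha)$ in $k'$. Let $\chi'_{u_0}$ be the character of $k'$ attached to $u_0$ at $w_0'$. Then $p\chi'_{u_0}$ has values in $\ZZ_p$ by (A1), and
$$p\chi'_{u_0}(\fL)=h^{-1}u_0(\alpha/\bar\alpha)=\chi_{u_0}(\fl)\in\ZZ_p^\times.$$
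This proves (3).
\end{proof}

\subsection{The Base Tower}\label{s33}

From now on $k$, $F$, $S$ and $u_0$ are as in Proposition \ref{base}, and $r=[F:\QQ]$. Choose surjections $u_i:U_i\to\ZZ_p$ and integers $m_i\ge2$ for $1\le i\le\lambda$. Put $m_0=1$ and
$$\chi=\sum_{i=0}^{\lambda}p^{m_i}\chi_{u_i}.$$
By (A1), $\chi$ has values in $\ZZ_p$ and $\chi\equiv p\chi_{u_0}\pmod p$. So $\chi$ is surjective and cuts out a $\ZZ_p$-extension $k_\infty/k$. By (A2), this extension is ramified exactly at $S$, and its inertia group at $w_i$ and at $\bar w_i$ is $p^{m_i}\ZZ_p$.

The reduction $\theta$ of $\chi$ is therefore unramified. By Proposition \ref{base}(2), it spans the unramified characters in $H(k)$, and $\theta_w\ne0$ for all $w\in S$. Thus every $w\in S$ is inert in $k_1$ and has decomposition group $\Gamma$.

\begin{proposition}\label{basetower}
The module $X(k_\infty)$ is finitely generated of rank $\lambda$ over $\ZZ_p$, with trivial action of $\Gamma$. For all $n\ge1$,
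$$e(k_n)=\sum_{i=1}^{\lambda}\max(0,\,n-m_i).$$
\end{proposition}

\begin{proof}
Apply Proposition \ref{generate} with $\psi=0$. The group $\Sel(\emptyset,\emptyset)$ then consists of unramified characters, so it equals $\langle\theta\rangle$. Hence $\Gamma$ acts trivially on $X(k_\infty)$, and the maximal unramified abelian pro-$p$ extension $M$ of $k_\infty$ is abelian over $k$.

It follows that $M$ is the largest abelian pro-$p$ extension of $k$ that is unramified outside $S$ and whose inertia groups inject into $\Gamma$. For $\cG=\Gal(M/k)$, class field theory gives an exact sequence
$$E_k\otimes\ZZ_p\longrightarrow\bigoplus_{i=0}^\lambda\bigl(p^{m_i}\ZZ_p\oplus p^{m_i}\ZZ_p\bigr)\longrightarrow\cG\longrightarrow A(k)\longrightarrow0,$$
in which the first map is given by the components of $\chi$ at $w_i$ and $\bar w_i$. By (A2), its image consists of families of the form $(-a_i,a_i)_i$. By Proposition \ref{base}(1) and Nakayama's lemma, it contains all such families.

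So $w_i$ and $\bar w_i$ have the same inertia group $I_i$ in $\cG$, and $\chi$ maps $I_i$ isomorphically onto $p^{m_i}\ZZ_p$. The sum of the $I_i$ is direct and has index $p$ in $\cG$. Hence $\cG$ has rank $\lambda+1$, and $X(k_\infty)$ has rank $\lambda$.

Let $\cG_n=\Gal(M/k_n)$, which has index $p^n$ in $\cG$. The Hilbert $p$-class field of $k_n$ lies in $M$, so $A(k_n)\cong\cG_n/\bigoplus_i(I_i\cap\cG_n)$. Therefore
$$e(k_n)=1+\sum_{i=0}^\lambda\max(0,n-m_i)-n,$$
and for $n\ge1$ the term $i=0$ equals $n-1$.
\end{proof}

\noindent Let $\cQ$ be the set of primes $\fq\nmid p$ of $k$ that are inert over $F$ and satisfy $N\fq\equiv1\pmod p$. This set is infinite, because $k\cap F(\mu_p)=F$. By (A3), all its members split completely in $k_\infty$.

\subsection{The Main Theorem}\label{s34}

For each $i$, fix characters $\psi_{w_i},\psi_{\bar w_i}\in H(F_{v_i})$ whose restrictions to $U_i$ are linearly independent. This is possible because the local degree is at least $2$. These characters are used in all the groups $\Sel(Q,R)$ below. Theorem \ref{main} will follow from Claims 1--4.

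\claim{1} $\Sel(\emptyset,\emptyset)=\langle\theta\rangle$.

\begin{proof}
Let $\phi\in\Sel(\emptyset,\emptyset)$. For each $w\in S$, the restriction of $\phi_w$ to the local units is $b_w\psi_w$ for some $b_w\in\FF_p$. Apply \eqref{recip} to the elements of $E_F$ and use Proposition \ref{base}(1). This shows that $b_{w_i}\psi_{w_i}+b_{\bar w_i}\psi_{\bar w_i}$ vanishes on $U_i$ for every $i$. So all $b_w$ are zero, and $\phi$ is unramified.
\end{proof}

\claim{2} Let $Q\subset\cQ$ be finite. Let $R'$ be a finite set of primes of norm $\equiv1\pmod p$ that are inert in $k_\infty$, and suppose that $\Sel(\emptyset,R')=\langle\theta\rangle$. Then for infinitely many primes $\fr$ there is a $\psi\in H(k)$ with the following properties, where $R=R'\cup\{\fr\}$.
\begin{enumerate}
\item $\psi$ has the chosen components on $S$ and is ramified exactly at $S\cup Q\cup R$.
\item $\fr$ is finitely decomposed in $k_\infty$, and is inert in $k_\infty$ if $p$ is odd.
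\item $\Sel(Q,R)=\langle\theta,\psi\rangle$.
\end{enumerate}

\begin{proof}
We first choose ramified characters $\psi_\fq$, for $\fq\in Q$, such that $\Sel(Q,R')=\langle\theta\rangle$. Suppose this has been done for a subset $Q'$, and let $\fq\in Q\setminus Q'$. The group $\Sel(Q',R'\cup\{\fq\})$ has dimension at most $2$. It contains $\theta$, and $\theta_\fq=0$, so its image in $H(k_\fq)$ has dimension at most $1$. There are $p\ge2$ ramified lines, so we can choose a ramified $\psi_\fq$ outside this image. Any $\phi\in\Sel(Q'\cup\{\fq\},R')$ then has $\phi_\fq=0$, and so lies in $\Sel(Q',R')=\langle\theta\rangle$. This completes the induction.

Next prescribe arbitrary ramified characters on $R'$, and trivial characters at the remaining places above $p$ and $\infty$. Apply Lemma \ref{aux}. The field $M\cap k_\infty$ is a finite layer $k_j$, so $g$ has an extension to $Mk_{j+1}$ that is nontrivial on $k_{j+1}$. If $p$ is odd, then $j=0$ by \eqref{disjoint}. Chebotarev's theorem now gives infinitely many $\fr$ satisfying (1) and (2).

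Finally, $\Sel(Q,R)$ has dimension at most $1+\dim\Sel(Q,R')=2$, and it contains $\theta$ and $\psi$.
\end{proof}

Let $L$ be cut out by such a $\psi$, and put $E_n=E_{k_n}$. Consider the map
$$\Phi_n^Q:E_n/p\longrightarrow\bigoplus_{\mathfrak Q}(O_{k_n}/\mathfrak Q)^\times/p,$$
where $\mathfrak Q$ runs through the $|Q|p^n$ primes of $k_n$ above $Q$. Let $d_n(Q)$ be the dimension of its cokernel. This number depends on $Q$ but not on $L$.

\claim{3} The limit $\mu(Q)=\lim_n d_n(Q)/p^n$ exists and is an integer, and $X(L_\infty)$ is pseudo-isomorphic to $(\Lambda/T)^\lambda\oplus(\Lambda/p)^{\mu(Q)}$.

\begin{proof}
For $w\in S$ the characters $\theta_w$ and $\psi_w$ are independent, so (D) holds. By Proposition \ref{generate}, $\Delta$ acts trivially on $X=X(L_\infty)$. Norm and extension of ideals give maps $X\to X(k_\infty)$ and $X(k_\infty)\to X$. Both composites are therefore multiplication by $p$, so the kernel and cokernel of the first map are killed by $p$.

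It follows that $X$ and $X(k_\infty)$ have the same localization at each height one prime other than $p\Lambda$. The localization of $X(k_\infty)$ at $p\Lambda$ is zero, so that of $X$ is killed by $p$. By Proposition \ref{basetower} and the structure theorem for $\Lambda$-modules, $X$ is pseudo-isomorphic to $(\Lambda/T)^\lambda\oplus(\Lambda/p)^{\mu'}$ for some integer $\mu'$.

For large $n$ the group $A(L_n)$ is a quotient of $X$, so it is fixed by $\Delta$. Theorem \ref{chevalley} gives
\begin{equation}\label{count}
e(L_n)=e(k_n)+t_n-1-\log_p[E_n:E_n\cap NL_n^\times],
\end{equation}
where $t_n$ is the number of primes ramified in $L_n/k_n$. The number of primes of $k_n$ above $S\cup R$ is bounded. Hence $t_n=|Q|p^n+O(1)$, and the logarithm in \eqref{count} differs from the rank of $\Phi_n^Q$ by $O(1)$. Thus
$$e(L_n)=e(k_n)+d_n(Q)+O(1).$$
Dividing by $p^n$ and using Theorem \ref{iwasawa}, we get $\mu'=\lim_n d_n(Q)/p^n$.
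\end{proof}

\claim{4} Every nonnegative integer equals $\mu(Q)$ for some finite $Q\subset\cQ$.

\begin{proof}
By Claim 1 we may take $R'=\emptyset$ in Claim 2, so the integer $\mu(Q)$ is defined for every $Q$. Clearly $\mu(\emptyset)=0$. Adding a prime to $Q$ increases $d_n(Q)$ by an amount between $0$ and $p^n$, so it increases $\mu(Q)$ by $0$ or $1$. Since $\dim E_n/p\le rp^n$, we also have $\mu(Q)\ge|Q|-r$. So as primes are added one at a time, $\mu(Q)$ tends to infinity and skips no value.
\end{proof}

\noindent Choose $Q$ with $\mu(Q)=\mu$. The fields $L$ given by Claim 2, with $R'=\emptyset$, then satisfy Theorem \ref{main} by Claim 3. This completes the proof of the Main Theorem.

\bigskip
We turn to Theorem \ref{nu}. If $\mu=0$ and $\lambda\ge1$, Proposition \ref{basetower} shows that $k_\infty/k_m$ has invariants $(\lambda,\,0,\,\lambda m-\sum_{i\ge1}m_i)$. A suitable choice of $m\ge0$ and of the $m_i\ge2$ makes the last entry any given integer.

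For the remaining assertions we assume that \emph{$p$ is odd}, and we evaluate \eqref{count} exactly. No $k_n$ contains $\mu_p$, so $\dim E_n/p=rp^n-1$. The group $V=V_\emptyset(k)$ is an extension of the $p$-torsion of $A(k)$ by $E_k/p$, so it has dimension $r$.

\claim{5} For every $\mu\ge0$ there is a set $Q\subset\cQ$ of $r+\mu$ primes such that no nontrivial element of $V$ is a $p$th power at all the primes of $Q$.

\begin{proof}
The elements of $V$ that are $p$th powers at a given $\fq\in\cQ$ form a subspace of codimension at most $1$, stable under complex conjugation. It is therefore enough to show that each eigenvector $x\in V$, with $\bar x=x^a$ and $a=\pm1$, fails to be a $p$th power at some $\fq\in\cQ$. At most $r$ primes then suffice, and the rest may be chosen freely.

The field $k(\mu_p,x^{1/p})$ is Galois over $F$. Let $C$ be its Galois group over $k(\mu_p)$, which has order $p$. Let $\sigma\in\Gal(k(\mu_p)/F)$ act as complex conjugation on $k$ and as $\zeta\mapsto\zeta^a$ on $\mu_p$. Then $\sigma$ has order $2$ and acts trivially on $C$. So the preimage of $\langle\sigma\rangle$ is cyclic of order $2p$, say with generator $g$. A prime of $F$ with Frobenius $g$ is inert in $k$, and the prime $\fq$ above it has Frobenius $g^2$, which generates $C$. Thus $\fq\in\cQ$, and $x$ is not a $p$th power at $\fq$.
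\end{proof}

\claim{6} Let $Q$ be as in Claim 5. There is an integer $c$ with $0\le c\le4\lambda+4$ such that, for all $R$ and $L$ as in Claim 2,
$$e(L_n)=\mu p^n+\lambda n-\sum_{i=1}^\lambda m_i+c+|R|\qquad\text{for large }n.$$

\begin{proof}
Let $n\ge1$, and regard $B_n=\ker\Phi_n^Q$ as a subgroup of $k_n^\times/p$. Since $\mu_p\not\subset k_n$, inflation and restriction identify $k_j^\times/p$ with the $\Gal(k_n/k_j)$-invariants of $k_n^\times/p$ for each $j\le n$. A $\Gamma$-invariant element of $B_n$ thus lies in $V_S(k)$. It is a $p$th power at each prime of $Q$, since these primes split completely. By Claim 5, if it lies in $V$ then it is trivial.

We show that $\Gamma$ acts trivially on $B_n$. If not, then as $\gamma-1$ is nilpotent on $B_n$, there is a $y\in B_n$ such that $x=y^{\gamma-1}$ is nontrivial and $\Gamma$-invariant. In characteristic $p$ we have $\gamma^p-1=(\gamma-1)^p$, so $y$ is fixed by $\gamma^p$ and lies in $k_1^\times/p$. Each $w\in S$ is inert in $k_1$, so the valuation of $y^{\gamma-1}$ at $w$ is divisible by $p$. Hence $x\in V$, a contradiction.

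So $B_n\subset V_S(k)$ and $B_n\cap V$ is trivial. The valuations at $S$ embed $B_n$ in $\FF_p^S$, and therefore $\kappa_n=\dim B_n\le2\lambda+2$.

If $v\in S\cup R$, then $k_n/k$ has local degree $p^n$ at $v$. The norm residue symbol of $x\in k^\times$ for $L_n/k_n$ at the prime above $v$ is then $\psi_v(x^{p^n})=0$. So the elements of $B_n$ are local norms everywhere, and $B_n$ is exactly the image of $E_n\cap NL_n^\times$ in $E_n/p$.

Let $s_n\le2\lambda+2$ be the number of primes above $S$ that ramify in $L_n/k_n$. Then $t_n=(r+\mu)p^n+s_n+|R|$, and \eqref{count} becomes
$$e(L_n)=e(k_n)+t_n-1-(rp^n-1-\kappa_n)=e(k_n)+\mu p^n+|R|+s_n+\kappa_n.$$
The sum $s_n+\kappa_n$ depends only on $\chi$, $Q$ and the $\psi_w$ for $w\in S$, and not on $R$ or $L$. It is bounded, so by Theorem \ref{iwasawa} it is eventually equal to a constant $c$. Now apply Proposition \ref{basetower}.
\end{proof}

\claim{7} If $0\le d\le r-2\lambda-3$, there is a set $R'$ of $d$ primes satisfying the hypotheses of Claim 2.

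\begin{proof}
The space $E_F/p$ has dimension $r-1$ and injects into $k^\times/p$. It therefore contains independent elements $\varepsilon_1,\dots,\varepsilon_d$ that are killed by all $2\lambda+2$ characters $\psi_w$, $w\in S$. By \eqref{disjoint} and Chebotarev's theorem, there are primes $\fr_1,\dots,\fr_d$ of norm $\equiv1\pmod p$, inert in $k_1$ and hence in $k_\infty$, such that $\varepsilon_i$ is a $p$th power at $\fr_j$ exactly when $i\ne j$. Let $R'$ be the set of these primes.

If $\phi\in\Sel(\emptyset,R')$, then \eqref{recip} applied to $\varepsilon_j$ gives $\phi_{\fr_j}(\varepsilon_j)=0$. So $\phi$ is unramified at every $\fr_j$, and $\phi\in\langle\theta\rangle$ by Claim 1.
\end{proof}

\noindent Given $(\lambda,\mu,\nu)$, choose $m_1,\dots,m_\lambda\ge2$ so that
$$b=\nu+\sum_{i=1}^\lambda m_i\ge4\lambda+5.$$
This is possible if $\lambda\ge1$, or if $\lambda=0$ and $\nu\ge5$. Apply Proposition \ref{base} with $f_0=b+2\lambda+2$, so that $r\ge b+2\lambda+2$. Choose $Q$ by Claim 5, and let $c$ be as in Claim 6. Then $0\le b-c-1\le r-2\lambda-3$, so Claims 7 and 2 give a field $L$ with $|R|=b-c$. By Claim 6, $e(L_n)=\mu p^n+\lambda n+\nu$ for large $n$. This proves Theorem \ref{nu}.

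\begin{Corollary}
Let $p$ be any prime, and let $\lambda\ge0$ and $\nu$ be integers. The triple $(\lambda,0,\nu)$ is the triple of invariants of a $\ZZ_p$-extension of a number field if and only if $\lambda\ge1$ or $\nu\ge0$.
\end{Corollary}

\begin{proof}
For $\lambda\ge1$ this is Theorem \ref{nu}. If $\lambda=\mu=0$, then $\nu=e(K_n)\ge0$ for large $n$, and $p^\nu$ is the order of the Iwasawa module. Every finite $\Lambda$-module is an Iwasawa module by \cite{Oz}, so every $\nu\ge0$ occurs.
\end{proof}

\begin{exmp}
Take $\lambda=1$ and $m_1=9$. By Proposition \ref{basetower}, the class number of $k_n$ is prime to $p$ for $1\le n\le9$, and $e(k_n)=n-9$ from then on. Suppose that $p$ is odd and $r\ge13$. Ramify $r+1$ primes chosen by Claim 5, together with $S$ and $9-c$ primes that are inert in the tower. The resulting cyclic extension $L/k$ of degree $p$ satisfies
$$|A(L_n)|=p^{\,p^n+n}\qquad\text{for all large }n.$$
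\end{exmp}

\end{document}
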